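\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\tf}{\tilde f}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A universal critical scaling limit for three dimensional Ising spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that three dimensional Ising spin glasses with interactions of range $W$ have a continuum limit as $W\to\infty$, in samples of side $\lambda W^2$ at reduced temperatures of order $W^{-2}$. The overlap field converges in law and with all its moments, for every $\lambda$ and on both sides of the mean field ordering temperature. The limit is non-Gaussian and all its Fourier modes fluctuate. It is the same for $\pm J$, uniform, Gaussian and exponential interactions, and for diluted systems of large fixed mean coordination. The susceptibility, the Binder cumulant and the correlation length therefore have limiting finite size scaling functions, which do not depend on the interaction distribution.
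\end{abstract}

Universality at a second order transition consists of two assertions. The suitably rescaled order parameter should have a continuum limit, and this limit should have forgotten the microscopic interactions. For ferromagnets both have been studied rigorously by letting the interaction range grow while the sample is kept large enough for mean field theory to fail. The limit is then the $\Phi^4$ theory in two or three dimensions \cite{MW,GMW}.

For Ising spin glasses (ISGs) the second assertion has been disputed for thirty years. Bernardi, Prakash and Campbell \cite{BPC} estimated the ordering temperature $T_g$ and the exponents of $3d$ ISGs with $\pm J$, uniform, Gaussian and exponential interactions. They found values of $\eta$ from $-0.245$ to $-0.62$ and concluded that universality fails. Larger simulations favour a single class \cite{KKY,HPV}, with $T_g=1.1019(29)$ and $\eta=-0.3900(36)$ in the $\pm J$ case \cite{Janus}, although contrary evidence has also been reported \cite{LC}. All of this work is numerical.

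We will prove both assertions for $3d$ ISGs of large interaction range $W$. The theory expected in the limit is the cubic replica theory of Harris, Lubensky and Chen \cite{HLC}. Its dimensionless coupling in a sample of side $L$ is proportional to $(L/W^2)^3$, so mean field scaling is expected only for $L\ll W^2$. We take $L/W^2\to\lambda$ with $\lambda$ arbitrarily large. The result concerns statics, and it does not cover near neighbour interactions.

The closest rigorous results are of mean field type. Franz and Toninelli \cite{FT} showed that the free energy and the local overlaps of large range ISGs approach those of the Sherrington--Kirkpatrick (SK) model. Du and Huang \cite{DH} obtained the critical overlap law of the SK model, and independence of the distribution in that model is treated in \cite{CLSX,Pei}. As far as we know, no spatial non-Gaussian critical limit has been established for an ISG. One obstacle is that the replica action has zero components and defines no probability measure to which one could converge. We will construct the limit directly, by showing that the lattice models form a Cauchy sequence.

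Put spins $\sigma_x=\pm1$ on $(\mathbb Z/L\mathbb Z)^3$, and let $z=(2W+1)^3$. (Here $z$ is a coordination number; the dynamic exponent will not appear.) Pairs with $0<|x-y|_\infty\le W$ carry independent interactions $J_{xy}$ with a common symmetric law. The law may depend on $W$ and may have an atom at zero. With $\theta_{xy}=\tanh(J_{xy}/T)$, the Gibbs weight is proportional to $\prod(1+\theta_{xy}\sigma_x\sigma_y)$. We write $\av\cdot$ for the thermal average over independent replicas $\sigma^1,\sigma^2,\dots$ and $[\,\cdot\,]=\E\av\cdot$ for the full average. A \emph{mode} is one of the functions $1$, $\cos k\cdot x$, $\sin k\cdot x$ on $\mathbb T=(\mathbb R/\mathbb Z)^3$, with $k\in2\pi\mathbb Z^3\setminus\{0\}$. For a mode $e$ and $i\ne j$ let
\begin{equation}
q^{ij}(e)=L^{-3}\sum_x e(x/L)\,\sigma^i_x\sigma^j_x .
\end{equation}

\begin{theorem}
There are an absolute constant $\theta_0>0$ and, for each $\lambda>0$ and $\tau\in\mathbb R$, a family of random variables $Q^{ij}(e)$, with the following properties.

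(i) Let $W\to\infty$ along any sequence of systems with
\begin{equation}\label{scaling}
|\theta_{xy}|\le\theta_0,\qquad L/W^2\to\lambda,\qquad W^2\big(z\,\E\tanh^2(J/T)-1\big)\to\tau .
\end{equation}
Then the variables $W^2q^{ij}(e)$ converge to $Q^{ij}(e)$, jointly in law and with all joint moments. The limit depends only on $(\lambda,\tau)$, and its moments are continuous in $(\lambda,\tau)$.

(ii) The limit is centred, $\E\,Q^{12}(e)^2>0$ for every mode $e$, and
\[
\E\,Q^{12}(1)Q^{13}(1)Q^{23}(1)>0 .
\]
In particular it is not Gaussian, for any $(\lambda,\tau)$.
\end{theorem}

We first show that local overlaps have size $z^{-1/2}$ with very high probability. We then follow three paths of models, which change in turn the distribution, the shape of the interaction and the lattice itself. Along each path the derivative of any smooth function of the overlap field is smaller than a negative power of $z$. The expansions are a form of the cavity method \cite{Tal}, and the first path is a comparison of the kind used in \cite{CH}. Other borrowed ideas are credited where they occur.

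The paths require a wider class of systems. A \emph{model} has $N\asymp z^2$ sites with positions in $\mathbb T$, and independent symmetric couplings $|\theta_{xy}|\le\theta_0$. We assume the following, with fixed constants.
\begin{itemize}
\item[(M1)] $\E\theta_{xy}^k=m_kS_{xy}$ for even $k\ge2$. The matrix $S$ is symmetric and nonnegative with zero diagonal, and $m_2=1+t$ with $|t|\le Cz^{-2/3}$.
\item[(M2)] For $1\le j\le z$ we have $\sum_y(S^j)_{xy}\le C$ and $(S^j)_{xy}\le C(z^{-1}j^{-3/2}+N^{-1})$.
\item[(M3)] With overwhelming probability no nonzero coupling is longer than $r_0=z^{-1/3}\log z$. A ball of radius $r\ge r_0$ contains at most $CNr^3$ sites.
\end{itemize}
Thus $m_k\le2\theta_0^{k-2}$, and we may assume $m_4\le1/2$. The class is preserved when couplings are deleted, or deleted independently at random. Powers $S^j$ with $j>z$ have row sums at most $C^{1+j/z}$ and are harmless in the geometric series below.

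A quantity is \emph{negligible} if it is $O(z^{-D})$ for every $D$, and such terms are omitted. Overwhelming probability means that the complement is negligible. As in random matrix theory, $X\prec Y$ means that $|X|\le z^\varepsilon Y$ with overwhelming probability for each $\varepsilon>0$. All estimates are uniform over models and sites.

A \emph{test vector} is a deterministic vector $v$ with $\|v\|_1\prec1$ and $\|v\|_\infty\prec1/z$. The letters $A,B,B'$ denote nonempty even sets of replicas, and $\sigma^A_x=\prod_{i\in A}\sigma^i_x$. A \emph{field} is a variable $v\cdot\sigma^A$ with $v$ a test vector. The basic example is
\[
\varphi^A_x=(S\sigma^A)_x .
\]
We also set
\begin{equation}
\delta=z^{-3/5},\qquad g=(1-(1-\delta)S)^{-1}.
\end{equation}
The matrix $g$ is positive definite and has nonnegative entries.

To bound fields we observe an equilibrium configuration through Gaussian noise, as in stochastic localization \cite{Eldan}. Given nonnegative vectors $s,s'$, draw $\sigma^*$ from the Gibbs measure and put
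\[
h_x=s_x\sigma^*_x+\sqrt{s_x}\,\xi_x,\qquad h'_x=s'_x\sigma^*_x+\sqrt{s'_x}\,\xi'_x ,
\]
where the $\xi_x,\xi'_x$ are independent standard Gaussians. Let $\av\cdot_0,\av\cdot_1,\av\cdot_2$ be the Gibbs measures in the external fields $0,h,h+h'$. They are the conditional laws of $\sigma^*$ given the couplings and the corresponding observations. A replica of \emph{level} $j$ is drawn from $\av\cdot_j$. Given the couplings and $h$, the density of $h'$ relative to pure noise is $e^{\cL}$, where
\begin{equation}
\cL=\log\av{e^{h'\cdot\sigma}}_1-\tfrac12\|s'\|_1 .
\end{equation}
Throughout, $u=s+s'$ is \emph{admissible}, meaning that $\|u\|_\infty=O(z^{-1/2})$ and $u\cdot gu=O(1)$. The sum of two admissible vectors is admissible.

We call $\Phi=z^{-c}$, $0<c\le1/2$, a \emph{local bound} if $\varphi^{12}_x\prec\Phi$ for replicas of level 1, in every model and for every admissible $s$. Expanding an even power gives
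\begin{equation}\label{dom}
\av{(v\cdot\sigma^A)^p}\le\sum_{j=0}^2\av{(\bar v\cdot\sigma^{12})^p}_j\qquad\text{if }|v|\le\bar v,
\end{equation}
whatever the levels of the replicas in $A$. Indeed a product of two or more of the numbers $\av{\sigma_{y_1}\cdots\sigma_{y_p}}_j$, repetitions allowed, is bounded by the sum of their three squares. A local bound thus applies to all $\varphi^A_x$, uniformly in $A$.

We will weight averages by
\begin{equation}\label{G}
G(\cL)=\big(1+\log(1+e^{\cL/\omega})\big)^p,\qquad \omega\ge1,
\end{equation}
where $p\ge0$ is a fixed integer. This function is nondecreasing. Cauchy's estimate on discs of radius $\omega$ shows that $G_i=G^{(i)}/i!$ satisfies $|G_i|\le3^p\omega^{-i}G$. An \emph{observable} is a product $O=G_i(\cL)F$, where $F$ is a deterministic function of finitely many replicas. Its \emph{complexity} is $i$ plus the number of replicas.

Suppose that a bond $b=xy$ is absent, and write $\sigma_b=\sigma_x\sigma_y$ and $c_j=\av{\sigma_b}_j$. Inserting a coupling $\theta$ on $b$ has three effects. It multiplies the density of $(h,h')$ by $(1+\theta c_2)/(1+\theta c_0)$. It multiplies the weight of each replica of level $j$ by $(1+\theta\sigma_b)/(1+\theta c_j)$. It adds $\log\{(1+\theta c_2)/(1+\theta c_1)\}$ to $\cL$. Expand in $\theta$, represent each factor $c_j$ by a new replica, and average over $\theta$. This gives
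\begin{equation}\label{T}
[O]=[O]_{\setminus b}+[T_bO]_{\setminus b},\qquad
T_bO=S_b\sum_\nu c_\nu\,m_{|A_\nu|}\,O_\nu\,\sigma_b^{A_\nu}.
\end{equation}
Here $\setminus b$ means that $b$ is deleted, $O_\nu=G_{i_\nu}(\cL)F$, and the coefficients $c_\nu$ depend neither on $b$ nor on the values of $F$. Each set $A$ of the original replicas occurs once, with $c_\nu=1$ and $O_\nu=O$.

These series can be iterated. Let $n$ and $n_\nu$ be the complexities before and after the expansion, and let $\rho\ge1$. Then $\sum_{|A_\nu|=k}|c_\nu|\rho^{n_\nu-n}$ is at most the coefficient of $\theta^k$ in $\mathcal M(\rho^2\theta)^{n+1}$, where
\[
\mathcal M(\zeta)=\frac{1+\zeta}{(1-\zeta)(1+2\log(1-\zeta))}.
\]
Consequently $\sum_\nu|c_\nu|\theta_0^{|A_\nu|-2}\rho^{n_\nu}\le C(2\rho)^n$ when $\rho^2\theta_0$ is small. The number of nested expansions used below is bounded by an absolute constant. We fix $\theta_0$ so small that all the resulting series converge absolutely. A \emph{combination} means such a series. Bounds that are uniform in the sets $A$ can be summed term by term.

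In the next lemma $\cH$ is either $G(\cL)$ or a positive function of a fixed number of replicas, bounded above and below by powers of $z$. In both cases a polynomially bounded $X$ with $X\prec Y$, $Y$ deterministic, satisfies $[\cH|X|]\prec Y[\cH]$.

\begin{lemma}\label{cavity}
Let $\Phi$ be a local bound. Let $O\prec\Theta\cH$, with $\Theta$ deterministic, be a polynomially bounded multiple of some $G_i(\cL)$ whose factor $F$ does not involve the spins at $x$. Then
\begin{equation}\label{cav}
[O(\sigma_x^A-m_{|A|}\varphi_x^A)]=[O\sigma^A_x]_0+[\Pi_2O]+[\Pi_3O]
+O_\prec\big(\Theta(\Phi^4+u_x\Phi)[\cH]\big).
\end{equation}
In $[\,\cdot\,]_0$ all couplings at $x$ are deleted, and this term is $\prec\Theta u_x[\cH]$. The observable $\Pi_2O$ is a combination of terms $O_\nu\varphi_x^B\varphi_x^{B'}$ with $B\triangle B'=A$, with coefficients independent of $x$ and of the values of $F$. The observable $\Pi_3O$ is a combination of terms $O_\nu$ times three fields, or $O_\nu/z$ times one field. These fields are all $\prec\Phi$.
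\end{lemma}

\begin{proof}
Keep each coupling at $x$ independently with probability $r$, and write $[\,\cdot\,]_r$ for the average. By (\ref{T}), one bond changes $[\cH]$ by a factor $1+O(S_b)$. So $[\cH]$ is comparable in all these models, also after one more bond is deleted.

For any observable $O'$ we have $\frac d{dr}[O']_r=\sum_y[T_{xy}O']_{r,\setminus xy}$. Use $[\,\cdot\,]_{r,\setminus b}=[\,\cdot\,]_r-r[T_b\,\cdot\,]_{r,\setminus b}$ twice to obtain
\[
\frac d{dr}[O']_r=\sum_y[T_{xy}O']_r-r\sum_y[T_{xy}^2O']_r+r^2\sum_y[T^3_{xy}O']_{r,\setminus xy}.
\]
Give a field order one and a factor $1/z\le\Phi^2$ order two. The first sum multiplies $O'_\nu$ by $\sigma_x^B\varphi_x^B$, of order one. The second multiplies it by a constant $O(1/z)$, or by $\sigma_x^B\sum_yS_{xy}^2\sigma_y^B$, which has order three by (\ref{dom}). The third has order four because $\sum_yS_{xy}^3\le Cz^{-2}$.

Integrate this identity repeatedly, starting from $O'=O\sigma_x^A$. We obtain an expansion at $r=0$ through order three, with a remainder of order four. At $r=0$ the spins at $x$ are thermally independent of the others and have means $\prec\sqrt{u_x}$. So a term gains a factor $u_x$ unless all its spins at $x$ cancel.

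The terms in which they cancel are $m_{|A|}O\varphi_x^A$ at order one, the terms $\Pi_2O$ at order two, and terms of order three. None involves the spins at $x$. For such an observable the same expansion shows that $[\,\cdot\,]_1-[\,\cdot\,]_0$ starts at relative order two, apart from an error of relative size $u_x\Phi$. Returning to $r=1$ therefore changes only the terms of order three and the remainder.
\end{proof}

The expansion needs a first local bound, which must be obtained without it. We combine the successive pinning of Weitz \cite{Weitz} with the information percolation method of \cite{AB,PW}.

\begin{lemma}\label{crude}
$\Phi=z^{-1/1200}$ is a local bound.
\end{lemma}

\begin{proof}
By (M3) we may delete all couplings longer than $r_0$. Put $\ell=z^{0.01}$ and $\ell'=z^{0.1}\log^2z$.

We first bound two-spin correlations. In any Ising system with external fields, let $Z_{\pm\pm}$ be the partition functions with two spins $x,x'$ fixed, and put $K_{xx'}=\frac14\log(Z_{++}Z_{--}/Z_{+-}Z_{-+})$. Reversing all couplings at $x$ reverses $K_{xx'}$. The Poincar\'e inequality for the signs of these couplings gives $\E K_{xx'}^2\le\sum_y\E(\nabla_yK_{xx'})^2$, where $\nabla_y$ is half the difference under reversal of $\theta_{xy}$. For $y\ne x'$,
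\[
\nabla_yK_{xx'}=\frac14\sum_{\epsilon,\epsilon'=\pm1}\epsilon'\,
\mathrm{artanh}\big(\theta_{xy}\tanh(H^\epsilon+\epsilon'K^\epsilon_{yx'})\big).
\]
The effective field $H^\epsilon$ at $y$ and the coupling $K^\epsilon_{yx'}$ refer to the system with $\sigma_x=\epsilon$ and the bond $xy$ deleted. They do not depend on $\theta_{xy}$.

The derivative of $\mathrm{artanh}(|\theta|\tanh H)$ is even and decreases with $|H|$. Hence $|\nabla_yK_{xx'}|$ is at most the mean over $\epsilon$ of $|\theta_{xy}|\,|\phi(K^\epsilon_{yx'})|$, where $\phi(K)=2\,\mathrm{artanh}(\frac12\tanh K)$. This function is bounded, is less than $K$ for $K>0$, and equals $K-K^3/4+\dots$ near zero. So $\phi(K)^2\le(1-\eta)K^2+C\eta^2$ for small $\eta$. The term $y=x'$ contributes $O(1/z)$.

Take $\eta=z^{-0.1}$ and iterate $\ell'$ times, treating pinned spins as external fields. By (M2),
\begin{equation}\label{K}
\E K_{xx'}^2\le C(1-\eta/2)^{\ell'}+C\eta\le Cz^{-0.1}.
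\end{equation}
This holds conditionally on all couplings with no endpoint within $(\ell'+1)r_0$ of $x$. In zero field $\av{\sigma_x\sigma_{x'}}=\tanh K_{xx'}$.

Now let $\cB$ and $\cB'$ be the balls about $x$ of radii $(\ell+2)r_0$ and $(\ell+\ell'+4)r_0$. Let $Y$ be the ratio of the zero field partition functions, with weights $\prod(1+\theta_b\sigma_b)$, with and without the bonds touching $\cB$. Condition on the bonds not touching $\cB'$, and insert those touching $\cB$ one at a time. Each insertion adds at least $-\E\theta_b^2\av{\sigma_b}^2$ to $\E\log Y$. So (\ref{K}) gives $-\E\log Y\prec z\ell^3z^{-0.1}=z^{0.93}$.

The function $\log Y$ is Lipschitz in each coupling. Its martingale increments are therefore bounded, with total conditional variance at most $C|\cB'|\prec z^{1.3}$. The martingale Bernstein inequality \cite{Freedman} gives $\log Y\ge-z^{0.94}$ with overwhelming probability.

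Consider the probability law $\E^*=\E(Y\,\cdot)$. Under it $\sigma^*$ is uniform in $\cB$ and independent of the exterior. Given $\sigma^*$, the couplings touching $\cB$ are independent, with laws tilted by $1+\theta_b\sigma^*_b$. The measure $\av\cdot_1$ is still the posterior law of $\sigma^*$.

Fix a function $F(\sigma^*)$, condition on all observations except $\theta_b$, and let $c$ be the conditional mean of $\sigma^*_b$. Observing $\theta_b$ increases the mean square of the posterior mean of $F$ by
\[
\mathrm{Cov}(F,\sigma_b^*)^2\;\E\frac{\theta_b^2}{1-\theta_b^2c^2}\le\frac{\mathrm{Cov}(F,\sigma_b^*)^2}{1-c^2}\,\E\theta_b^2 .
\]
The right side is the gain from revealing $\sigma^*_b$ with probability $m_2S_b$. We make this replacement on each bond touching $\cB$, and call revealed bonds open. The two conditional laws of $h_y$ are within $\sqrt{s_y}$ in total variation, so $h_y$ can be simulated from an observation that reveals $\sigma^*_y$ with probability $Cz^{-1/4}$. We also reveal all spins outside $\cB$.

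Call $y_i$ \emph{isolated} if its open cluster lies in $\cB$ and contains no revealed site and no $y_j$ with $j\ne i$. Such a cluster can be reversed without changing any observation. Hence
\[
\E^*\av{\sigma_{y_1}\cdots\sigma_{y_p}}_1^2\le\mathbb P(\text{no $y_i$ is isolated}).
\]
Take an even $p\sim z^{0.95}$ and sum with weights $\prod_iS_{xy_i}$. A tuple in which fewer than $p/2$ sites occur exactly once has at least $p/4$ repetitions. Such tuples have total weight at most $C^p(p/z)^{p/4}$.

For any other tuple, explore in turn the clusters of those singly occurring sites that have not been visited. Stop an exploration when it reaches $\ell$ sites, or meets a revealed site, another $y_j$, or a site of an earlier exploration. Each exploration uses at most two of the $y_j$, so at least $p/4$ can be made. One that ends without being stopped finds an isolated site.

Each exploration is dominated by the branching process with mean matrix $m_2S$. Its survival probabilities obey
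\[
\pi_{j+1}(y)\le1-\prod_{y'}\big(1-m_2S_{yy'}\pi_j(y')\big)\le(1-\eta/2)(S\pi_j)(y)+C\eta^2,
\]
where now $\eta=\ell^{-2/5}$. So it survives $\sqrt\ell$ generations with probability at most $C\ell^{-2/5}$, and its mean size up to that time is at most $C\sqrt\ell$. The conditional probability of being stopped is thus at most $C(\ell^{-2/5}+\ell z^{-1/4}+p\ell^2/z)\le\ell^{-1/3}$.

We conclude that $\E^*\av{(\varphi_x^{12})^p}_1\le(Cz^{-1/1200})^p$. On the event $\log Y\ge-z^{0.94}$, the return from $\E^*$ to $\E$ costs at most $e^p$. Markov's inequality finishes the proof.
\end{proof}

A local bound improves itself. The mechanism is the sign of the quadratic term in (\ref{cav}), which remains favourable under the weight $G$.

\begin{lemma}\label{improve}
If $\Phi$ is a local bound and $s+s'$ is admissible, then replicas of level 1 satisfy
\begin{equation}\label{imp}
s'\cdot\sigma^{12}\prec1+\|s'\|_1(\delta+\Phi^{3/2}).
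\end{equation}
\end{lemma}

\begin{proof}
In (\ref{G}) take $p$ even, and let $\omega$ be $z^{2\varepsilon}$ times the right side of (\ref{imp}). Put $\mu_x=\av{\sigma_x}_2$ and $\beta_x=[G\mu_x^2]/[G]$. Apply Lemma \ref{cavity} with $O=G$ and $A=\{1,2\}$, both replicas being of level 2.

Consider first the terms of $\Pi_2G$ with $|B|=|B'|=2$. Attach a free spin $x$ to $y,y'$ by couplings $\theta,\theta'$, and put $Y_j=1+\theta\theta'\av{\sigma_y\sigma_{y'}}_j$. Including the change in the law of the observations, $G\mu_x^2$ becomes
\[
(\theta\mu_y+\theta'\mu_{y'})^2\,Y_2^{-1}Y_0^{-1}\,G\big(\cL+\log(Y_2/Y_1)\big).
\]
The terms in question are $\frac12m_2^2\sum_{y,y'}S_{xy}S_{xy'}$ times the coefficient of $\theta^2\theta'^2$. They equal
\[
m_2^2\{-G(V_2+V_0)+G'(V_2-V_1)\},\qquad V_j=\Big\langle\Big(\sum_yS_{xy}\mu_y\sigma_y\Big)^2\Big\rangle_j .
\]
For large $z$ we have $0\le G'\le G/2$, so this is at most $-GV_2/4$. Also $V_2\ge(\sum_yS_{xy}\mu_y^2)^2$.

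In each other term of $\Pi_2G$ we may assume $|B|\ge4$. Write
\[
\varphi_x^B=\sum_yR_{xy}(\sigma_y^B-m_{|B|}\varphi_y^B),\qquad R=S(1-m_{|B|}S)^{-1}.
\]
Separate $S_{xy}\sigma_y^{B'}$ from $\varphi_x^{B'}$ and apply Lemma \ref{cavity} at $y$. Since $B\ne B'$, the separated parts sum to $O_\prec(\Phi[G]/z)$. The rest is $\prec(\Phi^3+\Phi\hat u_x)[G]$, where $\hat u=\sum_{j\ge0}2^{-j}S^ju$. Jensen's inequality now gives
\begin{equation}\label{arm}
\beta_x\le m_2(S\beta)_x-\tfrac14(S\beta)_x^2+\frac{[G\sigma_x^{12}]_0}{[G]}+O_\prec(\Phi^3+\Phi\hat u_x).
\end{equation}

Put $\delta'=\delta+\Phi^{3/2}$ and use $\zeta^2/4\ge2\delta'\zeta-4\delta'^2$. We find $\beta\le(1-\delta')S\beta+O_\prec(\delta'^2+\hat u)$. Iteration gives $\beta\prec\delta'+gu$, because $g\hat u\le Cgu$. By admissibility,
\[
s'\cdot\beta\prec1+\|s'\|_1\delta' .
\]

The same bound holds uniformly when the second observation has strength $rs'$, $0\le r\le1$. Realize these observations by Brownian motions in $r$. The process $\cL$ then has drift $\frac12\sum_xs'_x\mu_x^2$ and quadratic variation rate $\sum_xs'_x\mu_x^2$. It\^o's formula gives
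\begin{equation}\label{ito}
\frac d{dr}[G]=\frac12\sum_xs'_x\,[(G'+G'')\mu_x^2].
\end{equation}
By the choice of $\omega$ this is at most $[G]$. Hence $\E\cL_+^p\le C_p\omega^p$.

Finally condition on the couplings and on $h$. Under pure noise, the projection of $e^\cL$ on the $p$th Wiener chaos has squared norm $\av{(s'\cdot\sigma^{12})^p}_1/p!$. Let $P$ be this projection divided by its norm. Then the norm equals the mean of $P$ under the true law of $h'$.

A normalized Gaussian polynomial of degree $p$ satisfies $\E_{\rm noise}\exp(c_p|P|^{2/p})\le2$ \cite[Ch.~6]{Janson}. Under the true law this reads $\E\exp(c_p|P|^{2/p}-\cL)\le2$, so $\E|P|\le C_p\E(1+\cL_+)^{p/2}$. Squaring and averaging gives $[(s'\cdot\sigma^{12})^p]\le C_p\omega^p$. Since $p$ and $\varepsilon$ are arbitrary, (\ref{imp}) follows.
\end{proof}

If $\|v\|_1\le1$ and $\|v\|_\infty\le1/z$, then $s'=\sqrt z\,|v|$ is admissible by (M2). Lemma \ref{improve} therefore replaces $\Phi$ by $\max(z^{-1/2},\Phi^{3/2})$. Starting from Lemma \ref{crude}, finitely many steps give
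\begin{equation}\label{local}
v\cdot\sigma^A\prec z^{-1/2}\qquad\text{for every field.}
\end{equation}
Averaging over longer distances gains a further power:
\begin{equation}\label{coarse}
\kappa\,\big(S(1-(1-\kappa)S)^{-1}v\big)\cdot\sigma^A\prec z^{-3/5},\qquad\kappa=z^{-2/5}.
\end{equation}
To see this take $s=0$ and $s'=z^{3/5}\kappa S(1-(1-\kappa)S)^{-1}|v|$. By (M2), $\|s'\|_1\le C/\delta$, $\|s'\|_\infty\le Cz^{-4/5}$, and
\[
s'\cdot gs'\le Cz^{6/5}\sum_{j\ge2}\kappa^2(j-1)(1-\kappa)^{j-2}\Big(\frac1{z\sqrt j}+\frac1{N\delta}\Big)\le C .
\]
So (\ref{imp}) and (\ref{dom}) apply.

From now on there are no observations and $G=1$, unless we say otherwise. We study functions $f$ of finitely many variables
\begin{equation}\label{psi}
\psi_i=\sqrt a\sum_xw_x\,e_i(x)\,\sigma_x^{A_i},\qquad|A_i|=2,
\end{equation}
where $a\asymp z^{-2/3}$, $0\le w_x\le CN^{-1/2}$, and the $e_i$ are modes. Let $H=(c_0+|\psi|^2)^k$, where $c_0$ is $1$ or $z^{-1/2}$ and $k\ge0$ is fixed. We assume that the derivatives of $f$ of order $j=0,1,2$ are bounded by $Cz^{j/4}H$. Put $\tf=f-[f]$. \emph{In the estimates of averages below, a factor $[H]$ on the right is understood.}

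A circle will mean that the spins at the site $y$ under discussion are set to zero. Since $\sqrt a\,w_y\le Cz^{-4/3}$,
\begin{equation}\label{taylor}
f=f^\circ+\sum_{|B|=2}\sigma_y^B\,(\partial_y^Bf)^\circ+O(z^{-13/6}H),
\end{equation}
where $\partial_y^Bf=\sum_{i:A_i=B}\sqrt a\,w_ye_i(y)\partial_if=O(z^{-13/12}H)$.

Call a field $v\cdot\sigma^A$ \emph{reducible} if $v=(1-m_{|A|}S)v'+\delta v''$ for some test vectors $v',v''$. Every field with $|A|\ge4$ is reducible. The next lemma says that local products are nearly uncorrelated with $f$.

\begin{lemma}\label{dec}
Let $M$ be a product of $n\le4$ fields, and let $X$ be a field.

(a) $[\tf\sigma_y^AM]\prec z^{-(n+1)/2}$ and $[\tf M]-[\tf^\circ M^\circ]\prec z^{-n/2-1}$.

(b) $[\tf M]\prec z^{-n/2-1/10}$.

(c) $[\tf\sigma_y^AX]\prec z^{-11/10}$. If $X$ is reducible the bound is $z^{-3/2}$.

(d) If $n=3$, one field is reducible, and the three replica sets have empty symmetric difference, then $[\tf M]\prec z^{-25/12}$.
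\end{lemma}

\begin{proof}
Write each field as $X_i=X_i^\circ+v_{i,y}\sigma_y^{B_i}$. We call the second term a \emph{contact}. It is $\prec1/z$, which gains $z^{-1/2}$ over (\ref{local}). The first part of (a) follows from this, (\ref{taylor}), and Lemma \ref{cavity} applied to $\tf^\circ M^\circ$. In the second part, a term with one contact gains another $z^{-1/2}$ from Lemma \ref{cavity}. Terms with several contacts, or with $f-f^\circ$, are already small enough.

For the other parts let $v\cdot\sigma^A$ be one field of $M$, let $M'$ be the product of the rest, and put $E_y=\sigma_y^A-m_{|A|}\varphi_y^A$. We will write $v\cdot\sigma^A$ as $\sum_yv'_yE_y$ plus a small field, with $\|v'\|_\infty\prec1/z$. The sum $\sum_yv'_y[\tf E_yM']$ then splits into three kinds of terms:
\begin{itemize}
\item the main terms $v'_y[\tf^\circ E_yM'^\circ]$;
\item terms containing $f-f^\circ$;
\item terms containing $\tf^\circ$ and $j\ge1$ contacts, whose coefficients have absolute sum $\prec z^{-j}$.
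\end{itemize}

We prove (b) by induction on $n$, starting from $[\tf]=0$. If $|A|\ge4$ take $v'=(1-m_{|A|}S)^{-1}v$. If $|A|=2$ take $v'=(1-(1-\kappa)S)^{-1}v$; the remaining field $(t+\kappa)Sv'\cdot\sigma^A$ is $\prec z^{-3/5}$ by (\ref{coarse}), as required. In both cases $\|v'\|_1\prec z^{2/5}$. By Lemma \ref{cavity} the main terms total $O_\prec(z^{2/5-1-(n-1)/2})$, which is the stated bound. The terms with $f-f^\circ$ are smaller.

A single contact with $B_i=A$ leaves $1/z$ times a product of $n-2$ fields, up to a relative error $z^{-1/2}$, and the induction hypothesis applies. A single contact with $B_i\ne A$ leaves a spin at $y$ or an extra field, and gains $z^{-1/2}$. Several contacts also gain $z^{-1/2}$. This proves (b).

Suppose next that $n=2$ and $v$ is reducible. The part $\delta v''$ contributes $\delta/z$. The three kinds of terms are each $\prec z^{-3/2}$; for the contact we use Lemma \ref{cavity} or $[\tf^\circ]\prec z^{-13/12}$. Thus $[\tf M]\prec z^{-3/2}$. Separating the contact of $X$, and using $[\tf]=0$, Lemma \ref{cavity} and (a), we also have
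\[
[\tf\sigma_y^AX]=m_{|A|}[\tf\varphi_y^AX]+O_\prec(z^{-3/2}).
\]
Together with (b), these two estimates give (c).

In (d) the part $\delta v''$ contributes $\delta z^{-3/2}=z^{-21/10}$. By Lemma \ref{cavity} and (a), the main terms are combinations of products of four fields, up to $O_\prec(z^{-5/2})$. They are $\prec z^{-21/10}$ by (b). The terms with $f-f^\circ$ are $\prec z^{-25/12}$. Since $A\triangle B_2=B_3$, a single contact with $X_2$ leaves
\[
[\tf^\circ\sigma_y^{B_3}X_3^\circ]-m_{|A|}[\tf^\circ\sigma_y^{B_2}\varphi_y^AX_3^\circ]\prec z^{-11/10}
\]
by (c) and (a), with total coefficient $\prec1/z$. The contact with $X_3$ is the same. The double contact leaves $[\tf^\circ]+O_\prec(z^{-1/2})$ with total coefficient $\prec z^{-2}$.
\end{proof}

We write $\simeq$ for equality up to $O_\prec(z^{-1/12}[H])$. This is the sum over the $N$ sites of errors $z^{-25/12}$.

\begin{lemma}\label{quad}
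If the rows of a matrix $K$ are test vectors, then
\begin{equation}\label{ward}
[\tf\;\sigma^A\cdot(1-m_{|A|}S)K\sigma^A]\simeq\sum_y[\tf\,\cC((K\sigma)_y,\varphi_y,\varphi_y)]+\sum_y[\partial_y^Af\,(K\sigma^A)_y].
\end{equation}
Here $\cC(X,\varphi,\varphi)$ is a combination of products $X^A\varphi^B\varphi^{B'}$ with $B\triangle B'=A$, whose coefficients depend on neither $y$ nor $K$. The last sum is absent if $|A|\ge4$. The formula remains true if a diagonal matrix with entries $O(1/z)$ is added to $S$, on the left or in $\varphi$.
\end{lemma}

\begin{proof}
The left side is $\sum_y[\tf E_yX_y]$ with $X_y=(K\sigma^A)_y$. The contact gives $K_{yy}[\tf(1-m_{|A|}\sigma_y^A\varphi_y^A)]\prec z^{-21/10}$, by Lemma \ref{dec}(c).

In $[\tf E_yX_y^\circ]$ insert (\ref{taylor}). The derivative terms give $[\partial_y^Af\,X_y]$ up to $O_\prec(z^{-25/12})$, because every other contribution contains a further field or a spin at $y$.

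Apply Lemma \ref{cavity} to $[\tf^\circ E_yX_y^\circ]$, and remove the circles by Lemma \ref{dec}(a). The term $\Pi_2$ gives $\cC$. The term $\Pi_3$ is $\prec z^{-21/10}$ by Lemma \ref{dec}(b), and the remainder is $\prec z^{-5/2}$. The last assertion follows from parts (c) and (a) of the same lemma.
\end{proof}

Consider now a path of models indexed by $r$, with a dot for $d/dr$. Assume that the rows of $\theta_0^{2-k}(m_kS)^{\textstyle\cdot}$ are test vectors, uniformly in $k$. Differentiating the law of each bond gives
\[
\frac d{dr}[f]=[\dot f]+\sum_b[\dot T_b\tf]_{\setminus b}.
\]
Restore the bond through $[O]_{\setminus b}=[O]-[T_bO]+[T_b^2O]-[T_b^3O]_{\setminus b}$. The last term sums to $O(N/z^3)$. The two middle terms give multiples of $[\tf]=0$, and for each site a combination of terms $z^{-1}[\tf\sigma_x^BX]$. These are covered by Lemma \ref{dec}(c). The first term gives quadratic forms in the $\sigma^{A_\nu}$. For $|A|\ge4$ such a form is $\simeq0$, by Lemma \ref{quad} with $K=(1-m_{|A|}S)^{-1}(m_{|A|}S)^{\textstyle\cdot}$ and Lemma \ref{dec}(d). We are left with
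\begin{equation}\label{path}
\frac d{dr}[f]\simeq[\dot f]+\frac12\sum_{\nu:|A_\nu|=2}c_\nu\,[\tf\;\sigma^{A_\nu}\cdot(m_2S)^{\textstyle\cdot}\,\sigma^{A_\nu}].
\end{equation}
Below, $\hat S$ is a matrix whose off-diagonal part is $S$ and whose diagonal is $O(1/z)$. Since $[\tf]=0$, it may replace $S$ in (\ref{path}). It may also replace $S$ in the definition of a reducible field.

The first path changes the distribution. In the systems of the theorem, $\hat S=\hat S_{\rm box}$ is the uniform kernel on a cube of $z$ sites, and $m_k=z\E\theta^k$. We place the site $x$ at $x/L$ and take
\begin{equation}\label{a}
w_x=N^{-1/2},\qquad a=W(W+1)/(6L^2).
\end{equation}
Call the couplings \emph{canonical} if $\theta_{xy}=\pm\theta_0$ with total probability $m_2S_{xy}/\theta_0^2$, and $\theta_{xy}=0$ otherwise. Interpolate linearly from the given law to the canonical law. Neither $f$ nor $m_2S$ changes, so $\frac d{dr}[f]\simeq0$. The couplings are canonical on the remaining paths.

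The second path changes the shape of the interaction. Let $p_a$ be the heat kernel on $\mathbb T$, with Fourier coefficients $e^{-a|k|^2}$, and let $\hat S_{\rm heat}=p_a(x-y)/N$. Take $\hat S=\hat S_{\rm box}+r\Delta$, where $\Delta=\hat S_{\rm heat}-\hat S_{\rm box}$.

Before periodization, $\hat S^j$ is a mixture of products of three symmetric log-concave sequences with variances $\asymp jW^2$. Each sequence is unimodal with maximum $O(1/(W\sqrt j))$. This proves (M2) on the first two paths, and (M3) is clear. It also bounds the $\ell^1$ norm of a first difference of $\hat S^j$ by $C/(W\sqrt j)$. Splitting the power into four factors bounds a fourth difference by $C/(W^4j^2)$ for $j\ge4$.

By (\ref{a}) and symmetry, the moments of $\Delta$ of order at most three are negligible. The discrete Taylor formula then shows that the rows of $\hat S^j\Delta$ satisfy
\[
\|\hat S^j\Delta\|_1\le C(1+j)^{-2},\qquad\|\hat S^j\Delta\|_\infty\le Cz^{-1}(1+j)^{-2}.
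\]
With $\hat g=(1-(1-\delta)\hat S)^{-1}$, it follows that $K=\hat g\Delta$ and $\hat gK$ have test vectors as rows. We have
\[
\Delta=(1-m_2\hat S)K+(t+\delta)\hat SK,\qquad K=(1-m_2\hat S)\hat gK+(t+\delta)\hat S\hat gK .
\]
The second identity shows that the rows of $K$ and $\hat SK$ give reducible fields.

Insert the first identity into (\ref{path}). Its last term contributes $N\delta z^{-3/2}\simeq0$, by Lemma \ref{dec}(c). For the other term use (\ref{ward}), where the cubic sum is $\simeq0$ by Lemma \ref{dec}(d). Each mode $e_i$ is an eigenvector of $K$ with eigenvalue $O(a^2/\delta)=O(a)$. By (\ref{local}) we have $\psi_i\prec z^{1/6}$, and hence
\begin{equation}\label{small}
a\,[|\psi_i\partial_if|]\prec z^{-1/4}.
\end{equation}
So the last sum in (\ref{ward}) is also $\simeq0$, and again $\frac d{dr}[f]\simeq0$.

The third path changes the lattice, and it is the one that produces a limit. Let $\Lambda,\Lambda'$ be the cubic lattices in $\mathbb T$ with $L^3$ and $L'^3$ sites, where $L\le L'\le2L$ and $z\asymp L^{3/2}$. On their disjoint union put
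\[
w_x=L^{-3/2}\cos r\ \ (x\in\Lambda),\qquad w_x=L'^{-3/2}\sin r\ \ (x\in\Lambda'),\qquad0\le r\le\pi/2,
\]
and $\hat S_{xy}=w_xp_a(x-y)w_y$. Then $\sum_xw_x^2=1$, so $\sum_xw_x\dot w_x=0$. Let $\gamma=\sum_xw_x^3$, and vary $a$ and $t$ so that
\begin{equation}\label{inv}
\Gamma_1=\gamma^2/a^3\qquad\text{and}\qquad\Gamma_2=t/a
\end{equation}
stay fixed. With $\alpha=\dot a/a=O(1)$, this means $\dot\gamma=\frac32\alpha\gamma$ and $\dot t=\alpha t$. At each end of the path one lattice is decoupled and does not enter $f$. We call the system on the other lattice the \emph{reference model} with parameters $\Gamma=(\Gamma_1,\Gamma_2)$.

For a smooth $F$ on $[0,\infty)$ that decays exponentially together with its derivatives, let $k_F$ be the kernel on $\mathbb T$ with Fourier coefficients $F(a|k|^2)$. Let $\{F\}$ be the matrix $w_xk_F(x-y)w_y$. Its rows are test vectors. We need the two functions
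\[
P(\zeta)=e^{-\zeta},\qquad U(\zeta)=\zeta/(e^\zeta-1),
\]
and we have $\hat S=\{P\}$.

These kernels vary on the scale $z^{-1/3}$, whereas the lattice spacings are of order $z^{-2/3}$. By Poisson summation, the mean over either lattice of a product of boundedly many translated kernels and modes equals its integral, up to a negligible error. In particular $\{F\}\{F'\}=\{FF'\}$, which gives (M2). If $F(0)=0$ then $\{F\}=(1-\hat S)\{F/(1-P)\}$, so the rows of $\{F\}$ give reducible fields.

Define
\[
(K_1)_{xy}=m_2\dot w_x\,p_a(x-y)\,w_y,\qquad K_2=-\tfrac\alpha2\{U\}.
\]
We have $\hat SK_1=0$ because $\sum_xw_x\dot w_x=0$. The matrix $\frac12(m_2\hat S)^{\textstyle\cdot}$ has the same quadratic form as $K_1+\frac\alpha2\{(t-m_2\zeta)P\}$. Using $(1-P)U=\zeta P$, we obtain the identity of quadratic forms
\begin{equation}\label{split}
\tfrac12(m_2\hat S)^{\textstyle\cdot}=(1-m_2\hat S)(K_1+K_2)+\tfrac{\alpha t}2\,\{(1-\zeta-U)P\}.
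\end{equation}
The last function vanishes at zero, so that term contributes $\simeq0$ by Lemma \ref{dec}(c). We apply Lemma \ref{quad} to the first term, with $\varphi=\hat S\sigma$.

In the cubic sum, $K_1$ contributes $\sum_y\dot w_yw_y^2$ times a function of the position $y$ to which Poisson summation applies. Now
\[
\sum_y\dot w_yw_y^2=\frac{\dot\gamma}3=\frac\alpha2\sum_yw_y^3 ,
\]
so in this sum $K_1$ can be replaced by $\frac\alpha2\{m_2P\}$. The whole cubic sum is therefore the one belonging to the matrix $\frac\alpha2\{P-U\}+\frac{\alpha t}2\{P\}$. Its rows give reducible fields, because $P(0)=U(0)$ and $|t|\le\delta$. By Lemma \ref{dec}(d) the cubic sum is $\simeq0$. This cancellation is the reason for keeping $\Gamma_1$ fixed.

In the last sum of (\ref{ward}), $K_1$ contributes a multiple of $\sum_yw_y\dot w_y=0$. The sets $A_i$ have $c_\nu=1$. So the total contribution of $K_2$ to (\ref{path}) is
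\begin{equation}\label{last}
-\frac\alpha2\sum_iU(a|k_i|^2)\,[\psi_i\partial_if],
\end{equation}
where $k_i$ is the wave vector of $e_i$. On the other hand (\ref{psi}) gives
\[
[\dot f]=\frac\alpha2\sum_i[\psi_i\partial_if]+\sum_{i,y}\sqrt a\,\dot w_ye_i(y)\,[\sigma_y^{A_i}\partial_if].
\]
The first sum cancels (\ref{last}), by $U(a|k_i|^2)=1+O(a)$ and (\ref{small}). In the second sum, Lemma \ref{cavity} replaces $\sigma_y^{A_i}$ by $m_2(\hat S\sigma^{A_i})_y$ at a cost $z^{-25/12}$ per site. What remains is again a multiple of $\sum_yw_y\dot w_y=0$. Thus on all three paths
\begin{equation}\label{flow}
\Big|\frac d{dr}[f]\Big|\le z^{-1/12+\varepsilon}\,[H]
\end{equation}
for large $z$, uniformly for $\Gamma$ in compact subsets of $(0,\infty)\times\mathbb R$.

\begin{proof}[Proof of (i)]
Take $c_0=1$ and apply (\ref{flow}) first to $f=H$. Between reference models of sides $L$ and $L'\le2L$, the quantity $\log[H]$ changes by $O(L^{-1/8+\varepsilon})$. This is summable over successive doublings, so every moment of $\psi$ is bounded as $L\to\infty$.

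Next let $f$ be a polynomial, or a bounded function with two bounded derivatives. By (\ref{flow}) its averages in the reference models form a Cauchy sequence, locally uniformly in $\Gamma$. The variables $\psi_i$ therefore converge in law and in moments. The limiting averages are continuous in $\Gamma$, being locally uniform limits of continuous functions.

The first two paths join a system satisfying (\ref{scaling}) to a reference model, and they change $[f]$ by $O(W^{-1/4+\varepsilon})$. By (\ref{a}) and (\ref{inv}), the parameters of that model satisfy $\Gamma_1\to216\lambda^3$ and $\Gamma_2\to6\lambda^2\tau$. Finally $\psi=\sqrt{aN}\,q$ and $aN/W^4\to\lambda/6$.
\end{proof}

\begin{proof}[Proof of (ii)]
We work in the reference models. Reversing one replica shows that the variables are centred. Let $\psi$ be the variable (\ref{psi}) for a mode $e$ and replicas $1,2$. Since $e$ is an eigenvector of $m_2S$ with eigenvalue $1+O(a)$,
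\[
a^{-1/2}\sum_yw_ye(y)\,[\psi(\sigma_y^{12}-m_2\varphi_y^{12})]=O([\psi^2]).
\]
On the left write $\psi=\psi^\circ+\sqrt a\,w_ye(y)\sigma_y^{12}$. The second part contributes $\int e^2+o(1)\ge1/3$. For the first part use Lemma \ref{cavity} and Lemma \ref{dec}(a,b), with $f=\psi$ and $H=(z^{-1/2}+\psi^2)^{1/2}$. It is $\prec z^{4/3-11/10}[H]$. Hence
\[
\tfrac13\le C[\psi^2]+z^{7/30+\varepsilon}\big(z^{-1/4}+[\psi^2]^{1/2}\big).
\]
As $7/30<1/4$, this forces $[\psi^2]\ge z^{-1/2}$ for large $z$.

Now apply (\ref{flow}) with $f=H=z^{-1/2}+\psi^2$. In a reference model $[H]\le2[\psi^2]$, so a doubling multiplies $[\psi^2]$ by $1+O(L^{-1/8+\varepsilon})$. Its limit is therefore positive.

For the third moment take $e=1$, and write $\psi_{ij}$ for the variable of replicas $i,j$. Introduce observations again, with $s=0$ and $s'_x=s_*=\zeta\sqrt{a/N}$ at every site, where $\zeta>0$ is fixed. This vector is admissible, since $s_*\asymp z^{-4/3}$.

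Inequality (\ref{arm}) holds with $G=1$ and $\Phi=z^{-1/2}$. Here $\beta_x$ does not depend on $x$, and $[\sigma_x^{12}]_0=\E\tanh^2h'_x\le2s_*$. So $\beta\le C(z^{-2/3}+\sqrt{s_*})$ for all strengths up to $s_*$. Integrating the drift of $\cL$ gives
\[
\E\cL\le CNs_*(z^{-2/3}+\sqrt{s_*})\le C\zeta(1+\sqrt\zeta)
\]
for large $z$, with $C$ independent of $\zeta$.

Given the couplings, the mean of $\cL$ is the relative entropy of $h'/\sqrt{s_*}$ with respect to a standard Gaussian vector. The covariance of $h'/\sqrt{s_*}$ is $1+s_*\Sigma$, where $\Sigma_{xy}=\av{\sigma_x\sigma_y}_0$. A Gaussian maximizes entropy at given covariance, so
\[
\E\cL\ge\tfrac12\E\,\mathrm{tr}\big(s_*\Sigma-\log(1+s_*\Sigma)\big)
\ge\tfrac14\zeta^2[\psi_{12}^2]-\tfrac16\zeta^3[\psi_{12}\psi_{13}\psi_{23}].
\]
Let $L\to\infty$ and then take $\zeta$ large. Since the limit of $[\psi_{12}^2]$ is positive, the two bounds on $\E\cL$ are compatible only if the limiting third moment is positive.
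\end{proof}

We can now return to the four distributions of \cite{BPC}, normalized to unit variance. Keep each bond with probability $c/z$, so that $c=z$ is the undiluted system. The temperature condition in (\ref{scaling}) becomes
\begin{equation}\label{Tg}
c\;\E\tanh^2(J/T)=1+\frac{\tau+o(1)}{W^2}.
\end{equation}
For $\pm J$ and uniform interactions, $|\theta|\le\theta_0$ holds as soon as $c$ exceeds a fixed constant. The mean coordination can thus stay bounded. For Gaussian and exponential interactions it is enough that $c\ge\log^3W$. Couplings with $|\theta|>\theta_0$ are then absent with overwhelming probability, and deleting them changes every moment negligibly.

For all four distributions, with $q=q^{12}(1)$, the rescaled susceptibility $L^3[q^2]/W^2$ converges to one positive function of $(\lambda,\tau)$. The Binder cumulant $\frac12(3-[q^4]/[q^2]^2)$ converges to one continuous function $g_*(\lambda,\tau)$. The second moment correlation length divided by $L$ also converges, because the lowest nonzero mode has positive limiting variance. The effective exponent $\eta_2$ of \cite{BPC}, measured between sizes $L$ and $2L$, tends to
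\[
-1-\log_2\frac{\E\,Q^{12}_{2\lambda,\tau}(1)^2}{\E\,Q^{12}_{\lambda,\tau}(1)^2},
\]
in which the distribution does not appear. Any static exponent defined by the large $\lambda$ behaviour of these functions is therefore common to all four distributions.

The ordering temperatures do depend on the distribution, through (\ref{Tg}). Suppose that $g_*(\lambda,\cdot)-g_*(2\lambda,\cdot)$ changes sign at an isolated zero $\tau_*$. Then for each distribution and large $W$, the Binder curves cross at a temperature satisfying (\ref{Tg}) with the same $\tau=\tau_*$. For large $c$ the root of $c\,\E\tanh^2(J/T)=1$ is $T^2=c-\frac23\E J^4+O(1/c)$. The fourth moments are $1$, $9/5$, $3$ and $6$ for the $\pm J$, uniform, Gaussian and exponential laws. The temperatures thus decrease in the order found numerically in \cite{BPC}.

Three questions remain outside the theorem. It does not determine the behaviour as $\lambda\to\infty$, and so does not prove that $T_g>0$ in infinite volume. It does not treat the dynamic exponents. It does not reach the near neighbour lattice on which the simulations were made. It does show that three dimensional ISGs have a non-Gaussian continuum limit at every value of the cubic coupling, and that the interaction distribution leaves no trace in this limit.

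\end{document}
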